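# The Boltzmann hypothesis for generic quantum spin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for a Baire-generic translation-invariant quantum spin interaction with summable decay, in any dimension, every translation-invariant stationary state is a mixture of Gibbs states. We also prove that this property holds for some interactions that decay faster than every exponential and lie arbitrarily close to non-interacting spins. For all these systems, every energy eigenstate of a large box is locally close, after spatial averaging, to a mixture of Gibbs states. The same holds at most times for the evolution of every initial state.

## 1. Introduction

### 1.1 The problem and previous results

Cipolloni, Erdős, Henheik and Kolupaiev [CEHK] prove the eigenstate thermalisation hypothesis (ETH) for deformed Wigner matrices and use it to study equipartition of energy. There a mean-field random matrix stands in for a many-body Hamiltonian. The question behind such work is whether a typical Hamiltonian with spatially decaying interactions has any non-thermal stationary states.

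In infinite volume, the expected answer is the *Boltzmann hypothesis*: every translation-invariant stationary state is a mixture of Gibbs states. Nachtergaele and Yau [NY] assume its continuum version to derive the Euler equations from quantum dynamics. For spin systems, identifying the long-time limit states is the aim of the programme of Jakšić, Pillet, Tauber and Szczepanek [JPT, JPS].

The strongest previous results that I know are the following.

- **Random matrices.** ETH holds for Wigner matrices [CES] and many extensions [CEHK, CEH, EHR], including translation-invariant spin systems with mean-field interaction [SHRE].
- **Local Hamiltonians.** Most eigenstates are thermal [Mo]. Typical members of suitable ensembles of initial states thermalise, at high temperature [PC] or in one dimension [PSBM]. These results allow exceptional non-thermal states.
- **Floquet systems.** ETH holds for all eigenstates of certain Clifford circuits [T], and certain Clifford automata thermalise large classes of states [KR]. These systems have no conserved energy and reach infinite temperature.
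- **Infinite Hamiltonian systems.** Classical versions of the hypothesis are known after noise is added to the dynamics [OVY, FFL]. The thermalisation theorems of [JPS] assume that the limit state is already an equilibrium state of some regular interaction.

To my knowledge, the Boltzmann hypothesis had not been proved for any nontrivial time-independent spin interaction.

### 1.2 Results

Fix $d\ge1$ and $q\ge2$. Let $\mathfrak A=\bigotimes_{x\in\mathbb Z^d}M_q(\mathbb C)$, with local subalgebras $\mathfrak A_Z$ and translations $\tau_x$. Let $\Pi_Z:\mathfrak A\to\mathfrak A_Z$ be the normalised partial trace. We use the sup norm on $\mathbb Z^d$ and put $\Lambda_n=[-n,n]^d$. Define $\operatorname{var}_n(A)=\operatorname{dist}(A,\mathfrak A_{\Lambda_n})$ and
$$\|A\|_{\mathcal B}=\|A\|+\sum_{n\ge0}(n+1)^{d-1}\operatorname{var}_n(A),\qquad \|A\|_\mu=\|A\|+\sup_n \mathrm e^{\mu n}\operatorname{var}_n(A).$$

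An *interaction* is a self-adjoint $h\in\mathfrak A$, representing the Hamiltonian $\sum_x\tau_xh$. We use two spaces.

- $\mathcal B$ is the Banach space of interactions with $\|h\|_{\mathcal B}<\infty$. It contains all pair couplings $J$ with $\sum_x|x|^d|J(x)|<\infty$. For $d=1$ this is the usual summability condition giving bounded surface energy.
- $\mathcal E\subset\mathcal B$ is the Fréchet space of interactions with $\|h\|_\mu<\infty$ for every $\mu$.

The generator and the finite-volume Hamiltonians are
$$\delta_hA=i\sum_x[\tau_xh,A],\qquad H_\Lambda=\sum_{x\in\Lambda}\Pi_\Lambda\tau_xh .$$

Let $\mathcal S$ be the weak\* compact set of translation-invariant states, and let $s(\rho)$ be the entropy density. Write $e_-(h)$ and $e_+(h)$ for the minimum and maximum of $\rho(h)$ on $\mathcal S$. We define three subsets of $\mathcal S$.

- $\operatorname{Stat}(h)$ consists of the states with $\rho(\delta_hA)=0$ for all local $A$.
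- $\operatorname{Eq}(h)$ consists of the *Gibbs states*. These are the maximisers of $s(\rho)-\beta\rho(h)$ for some $\beta\in\mathbb R$, together with the states of energy $e_\pm(h)$, which correspond to $\beta=\mp\infty$.
- $\mathcal G(h)$ is the closed convex hull of $\operatorname{Eq}(h)$.

We say that $h$ **satisfies the Boltzmann hypothesis** if $e_-(h)<e_+(h)$ and
$$\operatorname{Stat}(h)=\mathcal G(h).$$

**Theorem 1.** *For every $d$ and $q$, the interactions satisfying the Boltzmann hypothesis contain a dense $G_\delta$ subset of $\mathcal B$.*

Each $h\in\mathcal E$ generates a dynamics $\alpha^h_t$ on $\mathfrak A$. Let $\Gamma$ be the group generated by all these automorphisms. Call $g$ *classical* if it is local and diagonal in the standard product basis. Put
$$\mathcal L=\{h\in\mathcal E:\ \alpha^h=\gamma\alpha^g\gamma^{-1}\text{ for some }\gamma\in\Gamma\text{ and some classical }g\}.$$
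These systems are completely localised.

**Theorem 2.** *For every $d$ and $q$, the interactions satisfying the Boltzmann hypothesis contain a dense $G_\delta$ subset of the closure $\overline{\mathcal L}\subset\mathcal E$. In particular, every classical interaction is a limit in $\mathcal E$ of interactions satisfying the Boltzmann hypothesis.*

For a state $\psi$ on a cube $\Lambda$, let $\psi_t$ be its evolution under $H_\Lambda$. Define its spatial average by
$$\overline\psi(A)=|\Lambda|^{-1}\sum_{x\in\Lambda}\psi(\Pi_\Lambda\tau_xA).$$
Write $\bar h_n=|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}\tau_xh$. A state $\rho\in\mathcal S$ has *sharp energy* if $\rho((\bar h_n-\rho(h))^2)\to0$. Fix a metric for the weak\* topology on all states.

**Corollary 3.** *Let $h\in\mathcal B$ satisfy the Boltzmann hypothesis.*

1. *As the cube $\Lambda$ grows, $\operatorname{dist}(\overline\psi,\mathcal G(h))\to0$ uniformly over all eigenstates $\psi$ of $H_\Lambda$.*
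2. *As $|\Lambda|,T\to\infty$ at any relative rate, uniformly over all initial states $\psi$,*
$$\frac1T\int_0^T\operatorname{dist}(\overline{\psi_t},\mathcal G(h))\,dt\to0 .$$
3. *If $h\in\mathcal E$, the same holds for $\rho\circ\alpha^h_t$ as $T\to\infty$, uniformly in $\rho\in\mathcal S$.*
4. *Every state in $\operatorname{Stat}(h)$ with sharp energy is a Gibbs state.*

Suppose the Gibbs state at energy density $e$ is unique. By parts 1 and 4, any sequence of averaged eigenstates whose limit has sharp energy $e$ converges to that Gibbs state. In particular, it divides its energy among the terms of the Hamiltonian in the thermal proportions.

**What is not proved.** The theorems give no rates and do not decide any particular finite-range model. Genericity is meant in the sense of category. I do not exclude that an eigenstate or an evolved state contains large regions at different temperatures. This is why mixtures appear, and it makes part 1 weaker than the textbook strong ETH.

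### 1.3 Method

At a generic interaction, every stationary state persists approximately under all small perturbations. We show that an extremal stationary state that is not Gibbs cannot persist.

Such a state has less entropy than its energy allows. Its content in a large cube can therefore be compressed into a smaller cube. On the freed sites we write patterns that make the space-time translates of the compression operator almost orthogonal. Summing these translates gives a bounded, almost conserved operator $X$. In all nearby states $X^*X$ has expectation bounded below, while $XX^*$ has small expectation. Adding a small multiple of the translates of $X+X^*$ then destroys stationarity.

The category argument uses Fort's theorem [Fo], in the spirit of Oxtoby and Ulam [OU]. Theorem 2 adapts the conjugation method of Anosov–Katok and Fathi–Herman [AK, FH]. Stability as a criterion for equilibrium goes back to [HKT], and thermalisation by a small perturbation to [D]. The compression is that of [Sch].

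## 2. Standard facts

### 2.1 Locality

Allow complex multiples and sums in $\mathcal B$ and $\mathcal E$ when speaking of observables. Local elements are dense in $\mathcal B$. Approximating both entries of a commutator by operators with disjoint supports gives
$$\sum_x\|[\tau_xh,A]\|\le C\|h\|_{\mathcal B}\|A\|_{\mathcal B}.\tag{1}$$
Hence stationary states annihilate $\delta_hA$ for every $A\in\mathcal B$.

For a cube $\Lambda$ of side $n$ and $A\in\mathfrak A_\Lambda$, summing over the distance to the boundary gives
$$\Big\|H_\Lambda-\sum_{x\in\Lambda}\tau_xh\Big\|\le Cn^{d-1}\|h\|_{\mathcal B},\qquad \|\delta_hA-i[H_\Lambda,A]\|\le Cn^{d-1}\|h\|_{\mathcal B}\|A\|.\tag{2}$$
By restricting states and by tiling, the extreme eigenvalues of $H_\Lambda/|\Lambda|$ converge to $e_\pm(h)$.

We use the Lieb–Robinson bound in the following form [NSY]. For $h\in\mathcal E$, $A\in\mathfrak A_Z$ and every $\mu$,
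$$\|\alpha_t^hA-\Pi_{Z+\Lambda_n}\alpha_t^hA\|\le C_\mu|Z|\,\|A\|\,\mathrm e^{-\mu n}.\tag{3}$$
The constant is uniform for $t$ and $h$ in bounded sets. By composition, each $\gamma\in\Gamma$ satisfies (3). It also preserves $\mathcal E$ and commutes with translations.

On $\mathcal E$ we have Duhamel's formula
$$\alpha^g_tA-\alpha^h_tA=\int_0^t\alpha^g_{t'}\,\delta_{g-h}\,\alpha^h_{t-t'}A\,dt'.\tag{4}$$
The dynamics $\alpha^h$ is determined by $\delta_h$, and $\alpha^{\gamma h}=\gamma\alpha^h\gamma^{-1}$. For $h\in\mathcal E$, stationarity is equivalent to invariance under $\alpha^h$.

Duhamel's argument and (2) give, for $A\in\mathfrak A_\Lambda$,
$$\|\alpha_t^hA-\mathrm e^{itH_\Lambda}A\mathrm e^{-itH_\Lambda}\|\le C|t|n^{d-1}\|h\|_{\mathcal B}\|A\|.\tag{5}$$
For fixed local $A$, the left side tends to zero as $\operatorname{dist}(0,\Lambda^c)\to\infty$, locally uniformly in $t$. This follows from the same argument, (3) and dominated convergence.

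Suppose $\delta_g=0$. Averaging (2) over unitaries $A\in\mathfrak A_\Lambda$ shows that $\sum_{x\in\Lambda}\tau_xg$ is within $Cn^{d-1}\|g\|_{\mathcal B}$ of $|\Lambda|\operatorname{tr}g$, where $\operatorname{tr}$ is the tracial state. In particular, $\rho(g)$ is constant on $\mathcal S$. If $\gamma\in\Gamma$ commutes with $\alpha^h$, we may take $g=\gamma h-h$ and obtain
$$\|\gamma(H_\Lambda)-H_\Lambda\|\le Cn^{d-1}(\|h\|_{\mathcal B}+\|\gamma h\|_{\mathcal B}).\tag{6}$$

### 2.2 States

The following facts are standard [BR, I]. The entropy density is the infimum over cubes of the entropy per site. It is affine and upper semicontinuous. Spatially ergodic states are dense in $\mathcal S$. Every $\rho\in\mathcal S$ has a unique ergodic decomposition $\rho=\int\nu\,d\mu_\rho(\nu)$, and
$$s(\rho)=\int s(\nu)\,d\mu_\rho,\qquad \rho(\bar h_nA)\to\int\nu(h)\nu(A)\,d\mu_\rho,\qquad \rho(\bar h_n^2)\to\int\nu(h)^2d\mu_\rho .$$

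The function $\sigma(e)=\max\{s(\rho):\rho(h)=e\}$ is concave. For $e_-<e<e_+$, a state of energy $e$ is therefore Gibbs exactly when its entropy is $\sigma(e)$. The set $\operatorname{Eq}(h)$ is closed, and almost all ergodic components of a Gibbs state are Gibbs. Hence
$$\mathcal G(h)=\{\rho\in\mathcal S:\mu_\rho(\operatorname{Eq}(h))=1\}.\tag{7}$$

The inclusion $\mathcal G(h)\subset\operatorname{Stat}(h)$ always holds. Indeed, for local $k=k^*$ the flow $\alpha^k$ preserves entropy density [LR]. If $\rho$ is Gibbs with $\beta\neq0$, then $\rho(\alpha^k_th)$ has an extremum at $t=0$. Thus $\rho(\delta_hk)=-\rho(\delta_kh)=0$. At $\beta=0$ the Gibbs state is the trace, which is stationary.

## 3. Reduction to an instability statement

The following proposition is proved in Section 4. It is essential that $\mathcal U$ does not depend on $h$ or $T$.

**Proposition 4.** *Let $h_*\in\mathcal B$, and let $\omega\in\mathcal S\setminus\operatorname{Eq}(h_*)$ have sharp energy. There are $r,C>0$ and a neighbourhood $\mathcal U\subset\mathcal S$ of $\omega$ such that the following hold for every $h\in\mathcal E$ with $\|h-h_*\|_{\mathcal B}<r$ and every $T>0$.*

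**(I)** *Suppose $\alpha_t^h\ne\tau_x$ for all $0<|t|\le T$ and all $x$. Then some $v\in\mathcal E$ satisfies $\|v\|_{\mathcal B}\le C/T$ and $\operatorname{Stat}(h+v)\cap\mathcal U=\emptyset$.*

**(II)** *Suppose $\alpha^h_T=\mathrm{id}$, and $\alpha_t^h\ne\tau_x$ for all $0<t<T$ and all $x$. Let $\vartheta\in\Gamma$ commute with $\alpha^h$ and satisfy $\vartheta\alpha_t^h\ne\tau_x$ for all $t,x$. Then there is $\gamma'\in\Gamma$, commuting with $\alpha^h$, such that no state in $\mathcal U$ is invariant under $\gamma'\vartheta\gamma'^{-1}$.*

**Lemma 5.** *For $h\in\mathcal B$, every extreme point $\omega$ of $\operatorname{Stat}(h)$ has sharp energy.*

*Proof.* In $\delta_h\bar h_n$, the commutators between two terms indexed by $\Lambda_n$ cancel. So (1) gives $\|\delta_h\bar h_n\|\to0$. The functional
$$\omega'(A)=\lim_n\omega(\bar h_nA)=\int\nu(h)\nu(A)\,d\mu_\omega$$
therefore annihilates $\delta_hA$, by the Leibniz rule. For small $t$, both functionals $\omega\pm t(\omega'-\omega(h)\omega)$ are stationary states. Extremality gives $\omega'=\omega(h)\omega$. Evaluating at $h$ proves the claim. ∎

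**Lemma 6 (Fort's argument).** *Let $\mathcal X$ be $\mathcal B$ or $\overline{\mathcal L}$. For $h_*$ in a dense $G_\delta$ subset of $\mathcal X$, every open set that meets $\operatorname{Stat}(h_*)$ also meets $\operatorname{Stat}(h)$ for all $h\in\mathcal X$ near $h_*$.*

*Proof.* Let $\mathcal V$ range over a countable base of $\mathcal S$. By (1) and compactness, the set
$$\mathcal X_{\mathcal V}=\{h\in\mathcal X:\operatorname{Stat}(h)\cap\overline{\mathcal V}\ne\emptyset\}$$
is closed, so its boundary is nowhere dense. Take $h_*$ outside all these boundaries. If $\mathcal U$ is open and $\omega\in\mathcal U\cap\operatorname{Stat}(h_*)$, choose $\omega\in\mathcal V\subset\overline{\mathcal V}\subset\mathcal U$. Then $h_*$ is an interior point of $\mathcal X_{\mathcal V}$. ∎

**Lemma 7.** *For each $T$, the local interactions with $\alpha_t^h\neq\tau_x$ for all $0<|t|\le T$ and all $x$ are dense in $\mathcal B$.*

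*Proof.* It suffices to approximate a local $h$ with $e_-(h)<e_+(h)$. Choose ergodic states $\rho_1,\rho_2,\rho_3$ with distinct energies $e_j$. By (2) and (6), $\rho_j(\alpha^h_t\bar h_n^2)\to e_j^2$ uniformly for $|t|\le T$. Three distinct points of a parabola are not collinear. We can therefore fix $k=\bar h_n^2$ such that, for every $|t|\le T$, the three points
$$\Big(e_j,\ \int_0^1\rho_j(\alpha^h_{ut}k)\,du\Big)\tag{8}$$
are not collinear.

We claim that $h+\epsilon k$ works for all small $\epsilon\neq0$. Otherwise $\alpha^{h+\epsilon k}_{t_\epsilon}=\tau_{x_\epsilon}$ along a sequence $\epsilon\to0$, with $0<|t_\epsilon|\le T$. By (3), the $x_\epsilon$ are bounded. Pass to a subsequence with $x_\epsilon=x$ and $t_\epsilon\to t$. Then $\alpha^h_t=\tau_x$.

Apply (4) at time $1$ to $t_\epsilon(h+\epsilon k)$ and $th$. The left side vanishes. Divide by the length of the nonzero vector $(t_\epsilon-t,\epsilon t_\epsilon)$ and pass to a further subsequence. We obtain a unit vector $(a,a')$ such that
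$$\delta_g=0,\qquad g=\int_0^1\alpha^h_{ut}(ah+a'k)\,du .$$
Thus $\rho_j(g)$ is independent of $j$. Since energy is conserved, the points (8) are collinear, a contradiction. ∎

### Proofs of Theorems 1 and 2

Let $p=|0\rangle\langle0|$ at the origin. The condition $e_-<e_+$ is open and dense in both spaces. For density, add a small multiple of $p$, or of $\gamma(p)$ when working in $\mathcal L$.

Take $h_*$ satisfying this condition and Lemma 6. Suppose $\operatorname{Stat}(h_*)\ne\mathcal G(h_*)$. By Krein–Milman, some extreme point $\omega$ of $\operatorname{Stat}(h_*)$ is not Gibbs. It has sharp energy by Lemma 5, so Proposition 4 supplies $r$, $C$ and $\mathcal U$.

Choose an open neighbourhood $\mathcal N\subset\mathcal X$ of $h_*$ on which $\|h-h_*\|_{\mathcal B}<r$, $e_-(h)<e_+(h)$, and
$$\operatorname{Stat}(h)\cap\mathcal U\neq\emptyset.\tag{9}$$

**Theorem 1.** Take $T$ so large that $\mathcal N$ contains the ball of radius $2C/T$ about $h_*$. Choose $h$ as in Lemma 7 within $C/T$ of $h_*$. Part (I) gives an interaction $h+v\in\mathcal N$ violating (9). ∎

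**Theorem 2.** Choose $h\in\mathcal L\cap\mathcal N$, with $\alpha^h=\gamma\alpha^g\gamma^{-1}$ and $g\in\mathfrak A_{\Lambda_n}$ classical. Replacing $h$ by $h+\gamma(g'-g)$ for a nearby classical $g'$, we may assume that $g$ has rational entries. Then $\alpha^g$ is periodic. It is nontrivial because $e_-(h)<e_+(h)$. Let $T$ be its least period.

Fix $|z|>2n$ and put $g_1=\pi\,p\,\tau_z(p)$. Classical flows commute with each other and fix $p$, so their products are never nonzero translations. For $a=|0\rangle\langle1|$ at the origin,
$$\alpha_1^{g_1}(a)=a(1-2\tau_zp)(1-2\tau_{-z}p),\qquad \alpha_t^g(a)\in\mathfrak A_{\Lambda_{2n}}.$$
Thus $\alpha_1^{g_1}\alpha_t^g$ is never the identity. Part (II) therefore applies to $\vartheta=\gamma\alpha_1^{g_1}\gamma^{-1}$ and gives $\gamma'$. Set
$$h_j=h+(jT)^{-1}\gamma'\gamma(g_1),\qquad j\in\mathbb N.$$
Since $\gamma'$ commutes with $\alpha^h$, the dynamics of $h_j$ is the conjugate by $\gamma'\gamma$ of the classical dynamics of $g+g_1/(jT)$. Hence $h_j\in\mathcal L$ and
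$$\alpha^{h_j}_{jT}=\gamma'\vartheta\gamma'^{-1}.$$
So $h_j$ has no stationary state in $\mathcal U$. But $h_j\to h$ in $\mathcal E$, which contradicts (9). ∎

## 4. Proof of Proposition 4

### Step 0. Constants

In this step $e_\pm$ and $\sigma$ refer to $h_*$, and $e=\omega(h_*)$. Since $\omega$ is not Gibbs, we have $e_-<e<e_+$ and can choose
$$s(\omega)<s_0<s_1<s_2<\sigma(e).$$
Put
$$p_*=\tfrac12(1-s_0/s_1),\qquad w_*=\tfrac12(e_+-e_-),\qquad \zeta=\tfrac12(e-e_-).$$
Choose a cube $Q$ and an invertible density matrix $\varrho$ on $Q$ such that $K=-|Q|^{-1}\log\varrho\ge0$ satisfies $\omega(K)<s_0$.

For small $\kappa$ with $1/\kappa\in\mathbb N$, put $\theta_D=(1-5\kappa)^d$ and $\theta_C=2\kappa^d\sum_{j\ge1}j^{-2d}$. Define $e'$ by
$$\theta_De'+\theta_C\frac{e_-+e_+}2+(1-\theta_D-\theta_C)e_-=e.\tag{10}$$
As $\kappa\to0$ we have $e'\to e$. Fix $\kappa$ such that $e_-<e'<e_+$ and $\theta_D\sigma(e')>s_2$. Fix $\nu\in\mathcal S$ with $\nu(h_*)=e'$ and $s(\nu)=\sigma(e')$.

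The function
$$\varphi(u)=\prod_{j\ge1}\cos^2(u\kappa^dj^{-2d})$$
is continuous and nonnegative, and $\varphi(0)=1$. At least $c|u|^{1/(2d)}-1$ of the cosines have an argument of modulus in $[1,2]$. So $\varphi$ decays faster than every power. Fix $\eta,c_0,C_0>0$ such that, for all $w\in[w_*/2,2w_*]$,
$$\int\varphi(wu)\,du\le C_0,\qquad \int\varphi(wu)(p_*-2\eta|u|)\,du\ge c_0.\tag{11}$$
Fix a multiple $J$ of $1/\kappa$ with $9/J\le\kappa$ and $2(5/J)^d(\|h_*\|+1)\le\eta/4$.

Finally, let $0<\epsilon\le\min(1,\eta/4,\zeta/4,w_*/2)$. In Step 6 we impose one more bound on $\epsilon$, which depends only on the constants already chosen. Choose $n$ with $\omega((\bar h_{*,n}-e)^2)<\epsilon^2$. Set $r=\epsilon$ and
$$\mathcal U=\{\rho\in\mathcal S:\ \rho(K)<s_0,\ \ \rho((\bar h_{*,n}-e)^2)<\epsilon^2\}.$$

Now fix $h$, $T$ and, in case (II), $\vartheta$. Write $\alpha=\alpha^h$ and $w=\frac12(e_+(h)-e_-(h))$, so that $w\in[w_*/2,2w_*]$. Put $I=[-T,T]$ in case (I) and $I=[-T/2,T/2]$ in case (II). The letter $\chi$ denotes any of the automorphisms $\alpha_t$ with $t\in I$, and in case (II) also any $\vartheta\alpha_t$.

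Let $m\to\infty$ through multiples of the side of $Q$, and put
$$b=m^4,\qquad \ell=Jb,\qquad B=[0,\ell)^d,\qquad N=\ell^d .$$
A *cell* is a cube $mz+[0,m)^d$ with $z\in\mathbb Z^d$. The error terms $o(1)$ and $O(m^{-\infty})$ may depend on $h,T,\vartheta$. They are uniform in $\rho\in\mathcal U$, in bounded times, and in the translations considered.

For a cube $\Lambda$ of side at least $b$, the operator $H_\Lambda/|\Lambda|$ is within $\epsilon+o(1)$ of an average of translates of $\bar h_{*,n}$. The triangle inequality and (6) give
$$\rho\circ\alpha_t\big((H_\Lambda/|\Lambda|-e)^2\big)^{1/2}\le2\epsilon+o(1)\qquad(\rho\in\mathcal U,\ |t|\le T).\tag{12}$$

### Step 1. A projection of small rank

Tile $B$ by translates of $Q$, and let $\bar K$ be the average of the corresponding translates of $K$. Then $\mathrm e^{-N\bar K}$ is a density matrix on $B$. Hence the spectral projection $\mathbf 1(\bar K\le s_1)$ has rank at most $\mathrm e^{s_1N}$.

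For $t_j=j/\ell\in[0,T]$, put $K_j=\mathrm e^{-it_jH_B}\bar K\mathrm e^{it_jH_B}$. Let $P\in\mathfrak A_B$ project onto the span of the ranges of the projections $\mathbf 1(K_j\le s_1)$.

If $|t-t_j|\le1/\ell$, the convergence stated after (5) gives $\|\alpha_tK_j-\bar K\|=o(1)$. Markov's inequality now shows that, for large $m$,
$$\operatorname{rank}P\le(T\ell+1)\mathrm e^{s_1N},\qquad \rho(\alpha_tP)\ge p_*\quad(\rho\in\mathcal U,\ 0\le t\le T).\tag{13}$$

### Step 2. The compression operator

We divide $B$ into four disjoint parts.

**Data.** Let $D=[\kappa\ell,(1-4\kappa)\ell)^d$. Let $\mathcal D$ be the spectral subspace on which $|H_D/|D|-\nu(h)|\le\eta/4$. We claim that, for large $m$,
$$\dim\mathcal D\ge\tfrac12\mathrm e^{s_2N}.\tag{14}$$

Let $\varrho_D$ be the product of the restrictions of $\nu$ to the cells of $D$. By (2) and Chebyshev's inequality, $\mathcal D$ has probability $1-o(1)$ in $\varrho_D$. In the same state, $-\log\varrho_D$ has mean at least $N\theta_Ds(\nu)$ and variance $O(Nm^d)=o(N^2)$. So the eigenvalues of $\varrho_D$ exceeding $\mathrm e^{-s_2N}$ have total mass $o(1)$. Therefore $1-o(1)\le\mathrm e^{-s_2N}\dim\mathcal D$, which proves (14).

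**Clock.** For each $1\le j\le\sqrt{\kappa\ell}$, take two cubes of side $\lfloor\kappa\ell/j^2\rfloor$. Place them in a row inside $[(1-4\kappa)\ell,\ell)^d$, at mutual distances greater than $2m$. They fit because $2\sum j^{-2}<4$ and $m\sqrt\ell=o(\ell)$. Their total volume is $\theta_CN+o(N)$. On each such cube $C$ put the vector
$$\Omega_C=(\Omega_-+\Omega_+)/\sqrt2,$$
where $\Omega_\pm$ are orthonormal eigenvectors for the extreme eigenvalues of $H_C$.

**Marker.** On $M=[4b,9b)^d$ put a pure product state, to be chosen in Step 4. All other estimates are uniform in this choice.

**Filler.** On each cell of $B$ disjoint from the preceding parts, put a ground vector of the cell Hamiltonian. On the $o(N)$ remaining sites put any unit vector. The corner $F=[0,4b)^d$, called the *flag*, consists of filler cells.

These choices define a unit vector $\Omega$ on $B\setminus D$. By (13) and (14), there is a partial isometry $W\in\mathfrak A_B$ with
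$$W^*W=P,\qquad \operatorname{Ran}W\subset\mathcal D\otimes\Omega .$$

We shall use the following estimate twice. Let $\pi_i,\pi_i'\in\mathfrak A_{Z_i}$ be projections, where the sets $Z_i\subset B$ have mutual distances greater than $2m$. Then
$$\Big\|\prod_i\pi_i\cdot\chi\Big(\prod_i\pi_i'\Big)\Big\|\le\prod_i\|\pi_i\chi(\pi_i')\|+O(m^{-\infty}).\tag{15}$$
To prove it, use (3) to replace $\chi(\pi_i')$ by $\Pi_{Z_i+\Lambda_m}\chi(\pi_i')$. The product becomes a tensor product of the operators $\Pi_{Z_i+\Lambda_m}(\pi_i\chi(\pi_i'))$, and partial traces are contractions.

### Step 3. The clock controls short times

Let $H_{\rm cl}$ be the sum of the Hamiltonians of the clock cubes. Let $H_{\rm rest}$ be the sum of $H_D$, $H_M$ and the Hamiltonians of the filler cells. These two operators act on disjoint sets, and (2) gives
$$\|H_B-H_{\rm cl}-H_{\rm rest}\|=o(N).$$

Put $e_c=\frac12(e_-(h)+e_+(h))$. For bounded $u$, the expectation of $\mathrm e^{iuH_{\rm cl}/N}$ in the clock vector is
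$$\mathrm e^{iu\theta_Ce_c}\varphi(wu)+o(1).$$
Indeed, each cube contributes a phase times a cosine. Each fixed factor converges, and the bound $\|H_C\|/N\le\|h\|\kappa^dj^{-2d}$ controls the tail.

By (10), for large $m$,
$$\|(H_{\rm rest}/N-e+\theta_Ce_c)W\|\le\eta/4+\eta/4+\epsilon+o(1)\le\eta .$$
The three errors come from the data window, the marker, and $h-h_*$. Combining these facts with (5) gives, locally uniformly in $u$,
$$\|W^*\alpha_{u/N}(W)\|\le\varphi(wu)+o(1),\tag{16}$$
$$\big\|W^*\alpha_{u/N}(W)-\varphi(wu)P\mathrm e^{-iu(H_B/N-e)}\big\|\le\eta|u|\varphi(wu)+o(1).$$
With (12) and (13), the last estimate implies that for $\rho\in\mathcal U$ and $0\le t\le T$,
$$\operatorname{Re}\rho\circ\alpha_t\big(W^*\alpha_{u/N}(W)\big)\ge\varphi(wu)(p_*-2\eta|u|)-o(1).\tag{17}$$

We also need an integrable bound in $u$. Let $C$ be a clock cube of side $a$, let $\pi_C$ project onto $\Omega_C$, and let $\Delta_a$ be the spectral width of $H_C$. By (5),
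$$\|\pi_C\alpha_t(\pi_C)\|\le|\cos(t\Delta_a/2)|+O(|t|a^{d-1}),\qquad \Delta_a/(2a^d)\to w.$$
Choose $t_0\in(0,T/2)$ small enough. Then the conditions $|t|\le t_0$ and $1\le w|t|a^d\le2$ force $a$ to be large, and the displayed bound is at most $3/5$.

At least $c|Nt|^{1/(2d)}-1$ clock cubes have side in this range. By (15),
$$\|W^*\alpha_t(W)\|\le C\exp(-c|Nt|^{1/(2d)})+O(m^{-\infty})\qquad(|t|\le t_0).\tag{18}$$

### Step 4. The marker controls the remaining times and translations

Call a pair $(\chi,x)$ *admissible* unless $\chi=\alpha_t$ with $|t|<t_0$ and $x=0$. The hypotheses imply that $\chi\tau_x\neq\mathrm{id}$ for every admissible pair. We claim that the marker can be chosen so that
$$\sum_{|x|<4b}\ \int_{\text{admissible }t\in I}\|W^*\chi\tau_x(W)\|\,dt=O(m^{-\infty}).\tag{19}$$
In case (II), the claim covers both families $\chi=\alpha_t$ and $\chi=\vartheta\alpha_t$.

Let $\xi_y\in\mathfrak A_{\{y\}}$, for $y\in\mathbb Z^d$, be independent Haar-distributed rank-one projections. Write $\langle\cdot\rangle_\xi$ for the corresponding product state, and put
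$$a(\chi,x)=\mathbf E\,\langle\chi\tau_x(\xi_{-x})\rangle_\xi\in[0,1].$$

Suppose $a(\chi,x)=1$. By continuity and translation covariance, $\langle\chi\tau_x(\xi_y)\rangle_\xi=1$ for every configuration $\xi$ and every $y$. So $\chi\tau_x$ preserves every pure product state. These states separate the elements of $\mathfrak A$, hence $\chi\tau_x=\mathrm{id}$.

Thus $a<1$ on admissible pairs. By (3), $a(\chi,x)\to1/q$ as $|x|\to\infty$, uniformly in $\chi$. For each fixed $x$, the admissible times form a compact set on which $a$ is continuous. Therefore $a\le a_0<1$ on all admissible pairs.

Fix an admissible pair with $|x|<4b$. At least $(b/2)^d$ sites $z$ satisfy $z+\Lambda_m\subset M$ and $z-x\in M$. For these sites put
$$\pi_z=\prod_{y\in z+\Lambda_m}\xi_y,\qquad \pi_z'=\tau_x(\xi_{z-x}).$$
Since $\pi_z$ has rank one on its support, (3) gives
$$\mathbf E\|\pi_z\chi(\pi_z')\|^2=\mathbf E\|\pi_z\chi(\pi_z')\pi_z\|\le a_0+o(1).$$

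The random variable here depends only on the sites in $(z+\Lambda_m)\cup\{z-x\}$. Greedily choose $m^2$ sites $z$, at mutual distances greater than $4m$, for which these sets are disjoint. This is possible because each choice excludes only $O(m^d)$ others.

Let $\pi_M=\prod_{y\in M}\xi_y$. Independence and (15) give
$$\mathbf E\|\pi_M\,\chi\tau_x(\pi_M)\|\le(a_0+o(1))^{m^2/2}+O(m^{-\infty})=O(m^{-\infty}).$$
Sum over $x$ and integrate over $t$. Choose as the marker a configuration for which the result is at most its expectation. Since $W=\pi_MW$, this proves (19).

### Step 5. The flag is unlikely in every state of $\mathcal U$

Let $F_0=[2b,3b)^d$ and
$$R=\mathbf 1\big(|H_{F_0}/b^d-e|\ge\zeta\big).$$
We claim that, for $\rho\in\mathcal U$ and $x\in[0,b)^d$,
$$\rho(R)^{1/2}\le2\epsilon/\zeta+o(1),\qquad \|(1-R)\chi\tau_x(W)\|=O(m^{-\infty}).\tag{20}$$
The first estimate follows from (12).

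For the second, put $A=b^{-d}\chi^{-1}(H_{F_0-x})$. The norm in question equals $\|\mathbf 1(|A-e|<\zeta)W\|$.

By (3), the operator $A$ is within $O(m^{-\infty})$ of an average $A'$ of $b^d$ uniformly bounded self-adjoint operators. They are supported in the cubes $y+\Lambda_{2m}\subset F$, for $y\in F_0-x$. By (6) and (2), the mean of $A'$ in the flag vector is $a=e_-(h)+o(1)$.

The flag vector is a product over cells. Expand the $2j$-th centred moment of $A'$. A term vanishes unless each of its indices lies within $O(m)$ of another. There are $O_j((bm)^{dj})$ such terms, so
$$\|(A-a)^jW\|^2\le C_j(m/b)^{dj}+O(m^{-\infty}).$$
On the spectral subspace $|A-e|<\zeta$ we have $|A-a|\ge\zeta/2$ for large $m$. Since $j$ is arbitrary and $b=m^4$, this proves (20).

### Step 6. The perturbation

In case (I), let $f(t)=\sqrt{2/T}\sin(\pi t/T)$ on $[0,T]$, extended by zero. In case (II), let $f=T^{-1/2}$ on the circle $\mathbb R/T\mathbb Z$. Define
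$$X=\sum_{x\in[0,b)^d}\int_0^Tf(t)\,\alpha_t\tau_x(W)\,dt,\qquad v=b^{-d}(X+X^*),\qquad X_z=\tau_{bz}X .$$
These operators lie in $\mathcal E$. Regrouping the translates gives
$$\delta_vA=i\sum_{z\in\mathbb Z^d}[X_z+X_z^*,A].\tag{21}$$

In this step, $C_1$ and the constants in $O(\epsilon)$ depend only on the quantities fixed before $\epsilon$. In particular, they do not depend on $h$, $T$ or $\vartheta$.

**Upper bounds.** Expand $X^*X$ and use Cauchy–Schwarz for $f$. By (16), (18), (19) and (11),
$$\|X\|^2\le b^d\|f\|_2^2\sum_{|x|<b}\int_I\|W^*\alpha_t\tau_x(W)\|\,dt\le J^{-d}C_0+o(1).\tag{22}$$

In case (I), integration by parts shows that $\delta_hX$ is obtained from $X$ by replacing $f$ with $-f'$. Since $\|f'\|_2=\pi/T$, the same estimate gives
$$\|\delta_hX\|\le C_1/T.\tag{23}$$
In case (II), $\alpha_tX=X$ for all $t$. Hence $\alpha^v$ commutes with $\alpha$.

Let $Y$ be $X$ or $\vartheta X$. By (3),
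$$\operatorname{dist}\big(Y,\mathfrak A_{[-k,\ell+b+k)^d}\big)=O(N^2\mathrm e^{-k})\qquad(k\ge0).\tag{24}$$
Expand $\delta_vY$ and $\delta_v^2Y$ using (21). The terms having some index $|z|>10J$ contribute $o(1)$ in total. To see this, localise each factor with $k=\lfloor b\max|z|/10\rfloor$. The resulting commutator vanishes, and the errors in (24) are summable.

Only a bounded number of terms remain. Thus (22) and (24) give, for large $m$,
$$\|\delta_v^2Y\|\le C_1,\qquad \|v\|_{\mathcal B}\le C_db^{-d}\ell^d\|X\|+o(1)\le C_1 .\tag{25}$$

**The main term.** By (18) and (19),
$$\rho(X^*X)=J^{-d}\int_0^T\!\!\int_{|u|\le Nt_0}f(t)f(t+u/N)\,\rho\circ\alpha_t\big(W^*\alpha_{u/N}(W)\big)\,du\,dt+o(1).$$
The bound (18) lets us pass to the limit in (17). With (11), we obtain
$$\rho(X^*X)\ge c_1-o(1),\qquad c_1=c_0J^{-d}.\tag{26}$$

**The other terms.** Put $R_z=\tau_{bz}R$. By (20),
$$X_z=R_zX_z+o(1),\qquad Y=R_0Y+o(1)$$
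in norm. By Cauchy–Schwarz, any bounded product beginning or ending with some $R_z$ has $\rho$-expectation $O(\epsilon)+o(1)$. This applies to $Y$, $X_zY$, $YX_z$ and $YX_z^*$. It remains to treat $X_z^*Y$, and there are three cases.

- If $|z|\le3$, then (19) gives $\|X_z^*Y\|=o(1)$, unless $z=0$ and $Y=X$.
- If some coordinate satisfies $z_i\ge4$, then $X_z$ commutes with $R_0$ up to $o(1)$, by (24). Hence $X_z^*Y=R_0X_z^*Y+o(1)$.
- If some coordinate satisfies $z_i\le-4$, then $Y$ commutes with $R_z$ up to $o(1)$. Hence $X_z^*Y=X_z^*YR_z+o(1)$.

Therefore, uniformly on $\mathcal U$,
$$\rho(\delta_vX)=i\rho(X^*X)+O(\epsilon)+o(1),\qquad \rho(\delta_v\vartheta X)=O(\epsilon)+o(1).$$

Let $Z=X$ in case (I) and $Z=X-\vartheta X$ in case (II). After enlarging $C_1$, we have for large $m$ and all $\rho\in\mathcal U$,
$$|\rho(Z)|\le C_1\epsilon,\qquad |\rho(\delta_vZ)|\ge c_1-C_1\epsilon,\qquad \|\delta_v^2Z\|\le C_1.\tag{27}$$
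The last requirement on $\epsilon$ in Step 0 is
$$C_1\epsilon<\min\{c_1/2,\ c_1^2/(8C_1)\}.$$

**Conclusion in case (I).** Put $\lambda=4C_1/(c_1T)$. By (23) and (27), every $\rho\in\mathcal U$ satisfies
$$|\rho(\delta_{h+\lambda v}X)|\ge\lambda c_1/2-C_1/T>0 .$$
So no state in $\mathcal U$ is stationary for $h+\lambda v$. Moreover, $\|\lambda v\|_{\mathcal B}\le4C_1^2/(c_1T)$.

**Conclusion in case (II).** Put $\lambda=c_1/(2C_1)$ and $\gamma'=\alpha^v_\lambda$. By Taylor's formula and (27), every $\rho\in\mathcal U$ satisfies
$$|\rho(\gamma'Z)|\ge\lambda c_1/2-C_1\lambda^2/2-C_1\epsilon=c_1^2/(8C_1)-C_1\epsilon>0.$$
A state invariant under $\gamma'\vartheta\gamma'^{-1}$ would instead satisfy $\rho(\gamma'X)=\rho(\gamma'\vartheta X)$, that is, $\rho(\gamma'Z)=0$. This proves Proposition 4. ∎

## 5. Proof of Corollary 3

Every limit point of spatial averages on growing cubes is translation invariant.

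For local $A$, let $\widetilde A=|\Lambda|^{-1}\sum\tau_xA$, summed over those $x\in\Lambda$ for which $\tau_xA\in\mathfrak A_\Lambda$. For such $x$,
$$\Pi_\Lambda\delta_h(\tau_xA)-i[H_\Lambda,\tau_xA]=i\sum_{y\notin\Lambda}\Pi_\Lambda[\tau_yh,\tau_xA].$$
By (1), this is uniformly bounded and tends to zero as $\operatorname{dist}(x,\Lambda^c)\to\infty$. Hence, uniformly in $\psi$,
$$\overline\psi(\delta_hA)=\psi(i[H_\Lambda,\widetilde A])+o(1).\tag{28}$$

**Part 1.** For an eigenstate, the commutator in (28) has expectation zero. Every limit point therefore belongs to $\operatorname{Stat}(h)=\mathcal G(h)$. Compactness gives the uniform statement.

**Part 2.** Take any sequence of cubes, times and initial states with $|\Lambda|,T\to\infty$. Consider the law of $\overline{\psi_t}$ for $t$ uniform in $[0,T]$. Along a subsequence, these laws converge to a probability measure $\mathbb P$ on $\mathcal S$.

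By (28), the time average of $\overline{\psi_t}(\delta_hA)$ is $O(\|A\|/T)+o(1)$. So the barycentre $\rho$ of $\mathbb P$ is stationary, and hence lies in $\mathcal G(h)$. Uniqueness of the ergodic decomposition gives $\mu_\rho=\int\mu_{\rho'}\,d\mathbb P(\rho')$. By (7), $\mathbb P$ is concentrated on $\mathcal G(h)$. Integrating the continuous function $\operatorname{dist}(\cdot,\mathcal G(h))$ proves the claim.

**Part 3.** The same argument applies, because
$$\int_0^T\rho(\alpha^h_t\delta_hA)\,dt=\rho(\alpha^h_TA)-\rho(A).$$

**Part 4.** Let $\rho$ be stationary with sharp energy $e$. If $e=e_\pm(h)$, then $\rho$ is Gibbs by definition. Otherwise, by (7), almost all its ergodic components are Gibbs states of energy $e$. They have entropy $\sigma(e)$, so $s(\rho)=\sigma(e)$ and $\rho$ is Gibbs. ∎
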